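# The space complexity of frequency sums via spectral deconvolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $(1\pm\varepsilon)$-approximation of $\sum_{i\le n}f(x_i)$ when the integer vector $x$ is presented as a stream of insertions and deletions. The function $f$ is nonnegative, vanishes at zero, and is otherwise arbitrary. We determine the memory required, up to logarithmic factors and powers of $\varepsilon$, and in the one-pass case up to a constant factor in the accuracy. The answer is the inverse square of a shortest-path length on the integers. The upper bound treats the counters of a sketch as a deconvolution problem with unknown noise and applies a spectral estimator followed by thresholding. The lower bound holds for all streaming algorithms. As a consequence we obtain zero-one laws for all functions, including the nearly periodic ones left open by Braverman, Chestnut, Woodruff and Yang.

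## 1. Introduction

A basic task in the analysis of data streams is to approximate a statistic of a long vector of counts without storing the vector. Alon, Matias and Szegedy [1] studied the moments $\sum_i|x_i|^s$ and asked for the space complexity of other functions of the counts. This question has been answered for large families of functions, but not in general.

Let $0\in A\subseteq\{-M,\dots,M\}$, and let $f:A\to[0,\infty)$ satisfy $f(0)=0$ and $f\not\equiv0$. A *turnstile stream* is a sequence of integer updates $x_i\leftarrow x_i+a$ applied to the zero vector of $\mathbb Z^n$. All entries stay in $[-M,M]$, and the final vector $x$ lies in $A^n$. The target is
$$F=F(x)=\sum_{i=1}^nf(x_i).$$
For $0<\varepsilon\le1/3$, let $S_p(\varepsilon)$ be the least number of bits with which a randomized $p$-pass algorithm returns $\hat F$ such that $|\hat F-F|\le\varepsilon F$ with probability at least $2/3$. We count the bits kept between updates. The rules of the algorithm may depend on $f$. Three questions arise:

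1. For which $f$ is the space sub-polynomial in $nM$?
2. When the space is polynomial, what is its order?
3. Is anything gained by many passes, or by a sketch tailored to $f$?

For $f(y)=|y|^s$ and large $M$, the space is polylogarithmic if $s\le2$ [1, 13], and is $n^{1-2/s}$ up to logarithms if $s>2$ [4, 14]. Braverman and Ostrovsky [9] proved a zero-one law for increasing functions, and Braverman and Chestnut [7] treated decreasing ones.

The closest work is that of Braverman, Chestnut, Woodruff and Yang [8]. They answered the first question for all functions except the *nearly periodic* ones. Roughly, these drop by a polynomial factor at arbitrarily large integers, and those integers are approximate periods. The same paper noticed the role of short integer combinations, and proved bounds of order $n/q^2$ for a promise problem in which one frequency is a signed sum of $q$ others. Pettie and Wang [16] gave sketches for all characteristic exponents of Lévy processes, which covers many nearly periodic functions. They conjectured that the Lévy–Khintchine formula leads to a full characterization. To our knowledge, none of the three questions has been answered for general $f$.

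Our estimator has an analogue in statistics. Belomestny, Trabs and Tsybakov [5], extending a univariate idea of Butucea and Matias [10], estimate a sparse covariance matrix from observations corrupted by noise of unknown law. They never estimate that law. They evaluate the empirical characteristic function at frequencies where the exponent of the signal dominates the exponent of the noise, and they threshold the resulting entrywise estimates.

A similar situation arises in the counters of CountSketch [12], where one coordinate is the signal and the coordinates colliding with it are the noise. A single spectral radius does not suffice here, because the useful frequencies depend on the arithmetic of $f$. We use a probability measure on frequencies, built from the following distance. For $R>0$ and $z\in\mathbb Z$, put
$$d_R(z)=\min\Big\{\sum_{j=1}^k\Big(\frac{f(y_j)}R+\frac1n\Big)^{1/2}:\ k\ge0,\ y_j\in A,\ z=\pm y_1\pm\dots\pm y_k\Big\},\tag{1}$$
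with $\min\emptyset=\infty$. With $u,v$ ranging over $A$ and $f(u)>0$, define
$$\kappa=\max_u\,d_{f(u)}(u)^{-2},\qquad \kappa_\varepsilon=\max_{u,v:\ f(v)\le(1-\varepsilon)f(u)}d_{f(u)}(u-v)^{-2}.\tag{2}$$
Then $1/2\le\kappa\le\kappa_\varepsilon\le n$ for $0<\varepsilon\le1$. Writing $\ell=\log(8nM)$, we prove for every $f$ that
$$
\begin{aligned}
c\,\kappa/p\ &\le\ S_p(\varepsilon)\ \le\ C\varepsilon^{-2}\ell^7\kappa\qquad(p\ge2),\\
c\,\varepsilon\kappa_{3\varepsilon}\ &\le\ S_1(\varepsilon)\ \le\ C\varepsilon^{-2}\ell^7\kappa_{\varepsilon/2}.
\end{aligned}\tag{3}
$$
In particular, two passes in sub-polynomial space suffice exactly when $\sqrt f$ is subadditive up to a sub-polynomial factor. The upper bounds use one linear sketch, which depends on $f$ only through its size.

Besides CountSketch, we borrow the subsampling scheme of Indyk and Woodruff [14] and the information statistics method of Bar-Yossef, Jayram, Kumar and Sivakumar [4]. Empirical characteristic functions were used for streaming in [15, 16]. Links between sketching and Hilbert space embeddings were developed in [2, 3].

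Section 2 constructs the spectral estimator of a single coordinate, and Section 3 turns it into an estimator of $F$. Section 4 contains the lower bounds and the zero-one laws. Section 5 gives examples and extensions. The remaining proofs are in Sections 6 and 7.

*Notation:* $c,C>0$ are numerical constants unless stated otherwise, $\mathrm i$ is the imaginary unit, and $t_+=\max(t,0)$. We use without comment that $d_R$ is even, subadditive and nonincreasing in $R$.

## 2. Spectral frequency estimators

Let $B$ be a power of two. For $t=1,\dots,T$, take independent hash functions $h_t:\{1,\dots,n\}\to\{1,\dots,B\}$ and $s_t:\{1,\dots,n\}\to\{\pm1\}$. Each has uniform, pairwise independent values. CountSketch stores the $TB$ counters $\sum_{j:h_t(j)=b}s_t(j)x_j$. Including the seeds, this takes $O(TB\ell)$ bits.

Fix a coordinate $i$. Multiplying its counter in row $t$ by $s_t(i)$ gives
$$Y_t=x_i+N_t,\qquad N_t=s_t(i)\sum_{j\ne i}s_t(j)\mathbb 1_{\{h_t(j)=h_t(i)\}}x_j .$$
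The errors $N_t$ are i.i.d. with an unknown characteristic function $\psi$. They can be far larger than $x_i$, because a huge coordinate may contribute almost nothing to $F$.

Let $\varphi_T(\theta)=T^{-1}\sum_te^{\mathrm i\theta Y_t}$ and $\varphi=\mathbb E\varphi_T$. For a candidate value $z$,
$$e^{-\mathrm i\theta z}\varphi_T(\theta)=e^{\mathrm i\theta(x_i-z)}+e^{\mathrm i\theta(x_i-z)}\big(\psi(\theta)-1\big)+e^{-\mathrm i\theta z}\big(\varphi_T(\theta)-\varphi(\theta)\big).$$
As in [5], this splits into a signal, a deterministic error and a stochastic error. We need frequencies at which $\psi$ is close to one while the signal still separates distant values of $z$. The next lemma, proved in Section 6, provides them.

**Lemma 1.** *Let $R>0$ and $\Delta\in(0,1]$. There is a probability measure $\mu$ on $[-\pi,\pi]$ such that $g(y)=\int(1-\cos\theta y)\,\mu(d\theta)$ takes values in $[0,1]$ on $\mathbb Z$ and satisfies*
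$$g(y)=1\ \text{ if }\ d_R(y)\ge\Delta,\qquad g(y)\le4\ell^2\Delta^{-2}d_R(y)^2\ \text{ for all }y\in\mathbb Z.$$

We define the *spectral frequency estimator* at scale $R$ by
$$\hat x_i\in\operatorname*{arg\,max}_{z\in A}\int\operatorname{Re}\big(e^{-\mathrm i\theta z}\varphi_T(\theta)\big)\,\mu(d\theta)=\operatorname*{arg\,min}_{z\in A}\frac1T\sum_{t=1}^Tg(Y_t-z).\tag{4}$$
Call the scale $R$ *admissible* for $x$ if
$$B\ge100\,\ell^2\Delta^{-2}\big(F(x)/R+1\big).\tag{5}$$

**Theorem 2.** *If $R$ is admissible for $x\in A^n$, then*
$$\mathbb P\Big(\max_{i\le n}d_R(\hat x_i-x_i)<\Delta\Big)\ge1-ne^{-T/50}.$$

*Proof.* Fix $i$ and $\theta$, and let $r_j\in[-\pi,\pi]$ be congruent to $\theta x_j$ modulo $2\pi$. We have $1-\cos r\le r^2/2$ for all $r$, and $r^2/2\le\frac{\pi^2}4(1-\cos r)$ for $|r|\le\pi$. By pairwise independence,
$$1-\operatorname{Re}\psi(\theta)\le\frac12\,\mathbb E\Big(\sum_{j\ne i}s_t(j)\mathbb 1_{\{h_t(j)=h_t(i)\}}r_j\Big)^2=\frac1{2B}\sum_{j\ne i}r_j^2\le\frac{\pi^2}{4B}\sum_j(1-\cos\theta x_j).$$
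The one-term representation of $x_j$ in (1) gives
$$\sum_jd_R(x_j)^2\le F(x)/R+1.\tag{6}$$
Integrating against $\mu$ and using Lemma 1, (6) and (5), we obtain
$$\mathbb Eg(N_t)\le\frac{\pi^2}{4B}\sum_jg(x_j)\le\frac{\pi^2}{100}<\frac1{10}.$$
By Hoeffding's inequality, $T^{-1}\sum_tg(Y_t-x_i)\le1/5$ with probability at least $1-e^{-T/50}$. On this event (4) gives the same bound with $\hat x_i$ in place of $x_i$.

The function $\sqrt{2g(y)}=\|1-e^{\mathrm i\theta y}\|_{L^2(\mu)}$ is even and subadditive. Hence
$$g(\hat x_i-x_i)\le\frac2T\sum_t\big(g(Y_t-\hat x_i)+g(Y_t-x_i)\big)\le\frac45.$$
Lemma 1 now implies $d_R(\hat x_i-x_i)<\Delta$. Summing the failure probabilities over $i$ gives the claim. ∎

The counters depend neither on $f$ nor on $R$, which enter only through the decoder (4). All scales can therefore be tried on the same sketch.

## 3. Thresholding

Let $K\ge\kappa_{\varepsilon/2}$ in the one-pass case and $K\ge\kappa$ in the two-pass case. Set
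$$\eta=\varepsilon/2,\qquad\delta=\varepsilon/20,\qquad\Delta=K^{-1/2}/3,\qquad L=\lceil\log_2n\rceil,\qquad T=\lceil C_0\ell\rceil,$$
where $C_0$ is a large numerical constant. Let $B$ be the least power of two with
$$B\ge100\,\ell^2\Delta^{-2}\big(2000(L+1)\delta^{-2}+1\big).\tag{7}$$

Draw independent sets $I_0,\dots,I_L\subseteq\{1,\dots,n\}$. Each index belongs to $I_r$ with probability $2^{-r}$, and these events are pairwise independent. Let $x^r$ be $x$ with the entries outside $I_r$ set to zero. We store a CountSketch of each $x^r$, and we keep $T$ independent copies of the whole construction.

The decoder tries guesses $G$ for the value of $F$. They range over the set $\mathcal G$ of powers of two that lie in $[f(u),2nf(u)]$ for some $u\in A$ with $f(u)>0$. Note that $|\mathcal G|\le(2M+1)(\log_2n+2)$, however widely the values of $f$ are spread. For a guess $G$, define the thresholds $\tau_r=2^{-r}\delta^2G/100$ and the increments of soft thresholding
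$$\chi_0(t)=(t-\tau_0)_+,\qquad\chi_r(t)=(t-\tau_r)_+-(t-\tau_{r-1})_+\quad(1\le r\le L).$$
Each $\chi_r$ is nondecreasing and vanishes on $[0,\tau_r]$.

For $i\in I_r$, let $\hat x_i$ be the estimator (4) computed from the sketch of $x^r$ at scale $R=\tau_r$. From it we form an estimate $\hat t_{i,r}$ of $f(x_i)$.

- **One pass.** Put $\hat t_{i,r}=f(\hat x_i)$.
- **Two passes.** For each copy and each $r$, build one list as follows. Go through $\mathcal G$ in decreasing order, add the indices $i\in I_r$ with $d_{\tau_r}(\hat x_i)>2\Delta$, and stop if the list reaches $B$ distinct elements. In the second pass, count the listed coordinates exactly. Put $\hat t_{i,r}=f(x_i)$ for listed $i$ and $\hat t_{i,r}=0$ otherwise.

Let $\hat F_G$ be the median, over the $T$ copies, of
$$\sum_{r=0}^L2^r\sum_{i\in I_r}\chi_r(\hat t_{i,r}).\tag{8}$$
The output is $\hat F_G$ for the largest $G\in\mathcal G$ with $\hat F_G\ge G/4$, and zero if there is no such $G$.

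**Theorem 3.** *Both procedures use at most $CK\varepsilon^{-2}\ell^7$ bits and return a $(1\pm\varepsilon)$-approximation of $F$ with probability at least $2/3$. In particular, the upper bounds in (3) hold.*

*Proof.* There are $T(L+1)$ sketches of $O(TB\ell)$ bits each, and $B=O(K\varepsilon^{-2}\ell^3)$. The lists need no more space. This proves the memory bound.

Condition on the sets $I_r$ and apply Theorem 2 with a union bound. For large $C_0$, the following holds with probability at least $9/10$: in every copy, for all $r$ and $G$ such that $\tau_r$ is admissible for $x^r$,
$$d_{\tau_r}(\hat x_i-x_i)<\Delta\qquad\text{for all }i\in I_r.$$
We work on this event. Writing $t=f(x_i)$ and $\hat t=\hat t_{i,r}$, we claim that whenever $\tau_r$ is admissible,
$$\chi_r\big((1-\eta)t\big)\le\chi_r(\hat t)\le\chi_r\big(t/(1-\eta)\big).\tag{9}$$

Consider first the one-pass procedure. If $\max(t,\hat t)\le\tau_r$, the first two terms in (9) vanish. Otherwise $\min(t,\hat t)>(1-\eta)\max(t,\hat t)$. Indeed, the opposite inequality and (2) would give
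$$d_{\tau_r}(\hat x_i-x_i)\ge d_{\max(t,\hat t)}(\hat x_i-x_i)\ge K^{-1/2}>\Delta.$$
So (9) follows from the monotonicity of $\chi_r$.

In the two-pass procedure, the guesses with admissible $\tau_r$ are processed first. Let $R_*$ be the smallest of these admissible scales. An index added at an admissible scale satisfies $d_{R_*}(x_i)\ge d_{\tau_r}(x_i)>\Delta$. By (6) and (5), applied to $x^r$, there are fewer than $B$ such indices, so the list does not fill up at these scales. If $t\ge\tau_r$, then $d_{\tau_r}(x_i)\ge K^{-1/2}=3\Delta$, and hence $i$ is listed. Thus $\chi_r(\hat t)=\chi_r(t)$ in all cases, which proves (9).

Now fix $G\in\mathcal G$ with $G\ge F$. By Lemma 7 in Section 6, each copy satisfies conditions (a) and (b) stated there with probability at least $3/4$. By Hoeffding's inequality, more than half of the copies do so, except with probability $e^{-T/8}$. For large $C_0$ this holds for all such $G$ simultaneously with probability at least $9/10$.

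Condition (a) and (7) make every $\tau_r$ admissible. Then (9) and condition (b) yield
$$(1-\eta)F-\delta G\le\hat F_G\le F/(1-\eta)+\delta G\qquad\text{for all }G\in\mathcal G\text{ with }G\ge F.\tag{10}$$

If $F=0$, then $\hat F_G<G/4$ for all $G$ and the output is zero. If $F>0$, the power of two $G_*\in[F,2F)$ belongs to $\mathcal G$, and (10) gives $\hat F_{G_*}\ge(\frac5{12}-\frac1{60})G_*>G_*/4$. The selected guess therefore satisfies $G\ge F$. It also satisfies $G/4\le\frac65F+G/60$, so $G\le6F$. By (10), the error is at most $0.6\,\varepsilon F+6\delta F<\varepsilon F$. ∎

## 4. Optimality

The estimator (4) needs the signal to be distant from zero in $d_R$. The next theorem shows that no algorithm can avoid this requirement: along a short path, many light coordinates can imitate one heavy coordinate.

**Theorem 4.** *For all $p\ge1$ and $\varepsilon\in(0,1/3]$,*
$$S_p(\varepsilon)\ge c\,\kappa/p\qquad\text{and}\qquad S_1(\varepsilon)\ge c\,\varepsilon\kappa_{3\varepsilon}.$$
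*These bounds hold even if random bits are stored for free and the streams have at most $2n$ updates.*

The proof is given in Section 7. Together, Theorems 3 and 4 establish (3) and answer the second and third questions. Up to the factors in (3), the total cost $pS_p$ is minimized at $p=2$, and one sketch serves all functions.

For the first question, let $f$ be defined on $\mathbb Z$ and take $A=\{-M,\dots,M\}$. Following [8], call $f$ *$p$-pass tractable* if $S_p(\varepsilon)\le(nM)^{o(1)}$ whenever $nM\to\infty$ and $\varepsilon\ge(nM)^{-o(1)}$. Put
$$\rho_M(z)=\inf\Big\{\sum_j\sqrt{f(y_j)}:\ |y_j|\le M,\ z=\pm y_1\pm\dots\pm y_k\Big\}.$$
With $|u|,|v|\le M$ and $f(u)>0$, define the *subadditivity defects*
$$D(M)=\max_u\frac{f(u)}{\rho_M(u)^2},\qquad D_\varepsilon(M)=\max_{u,v:\ f(v)\le(1-\varepsilon)f(u)}\frac{f(u)}{\rho_M(u-v)^2}.$$
Both take values in $[1,\infty]$ and are nondecreasing in $M$.

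**Corollary 5.** *Let $f:\mathbb Z\to[0,\infty)$ satisfy $f(0)=0$ and $f\not\equiv0$.*

*(i) For any fixed $p\ge2$, $f$ is $p$-pass tractable if and only if $D(M)\le M^{o(1)}$.*

*(ii) $f$ is one-pass tractable if and only if $D_\varepsilon(M)\le M^{o(1)}$ whenever $M\to\infty$ and $\varepsilon\ge M^{-o(1)}$.*

*Proof.* By Lemma 8 in Section 6, the infimum defining $\rho_M(u-v)$ is attained with $k\le2M$. Hence
$$R^{-1/2}\rho_M(u-v)\le d_R(u-v)\le R^{-1/2}\rho_M(u-v)+2M/\sqrt n.$$
The left inequality gives $\kappa\le D(nM)$ and $\kappa_\varepsilon\le D_\varepsilon(nM)$. Sufficiency then follows from Theorem 3.

For necessity, take $n=M^3$. The right inequality gives
$$D(M)^{-1/2}\ge\kappa^{-1/2}-2M^{-1/2},\qquad D_\varepsilon(M)^{-1/2}\ge\kappa_\varepsilon^{-1/2}-2M^{-1/2}.$$
By Theorem 4, tractability forces $\kappa\le M^{o(1)}$ in case (i). Applied with accuracy $\varepsilon/3$, it forces $\kappa_\varepsilon\le M^{o(1)}$ in case (ii). ∎

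## 5. Discussion and extensions

### 5.1. Characteristic exponents

By a *symmetric exponent* we mean a function $\Psi(y)=\sigma^2y^2+\int(1-\cos\theta y)\,\nu(d\theta)$, where $\nu$ is a Lévy measure. The following result is a multi-pass characterization of the kind anticipated in [16].

**Proposition 6.** *Assume that $(1+|y|)^{-b}\le f(y)\le(1+|y|)^b$ for some $b>0$ and all $y\ne0$. Then $f$ is two-pass tractable if and only if there are symmetric exponents $\Psi_M$ with $\Psi_M\le f\le M^{o(1)}\Psi_M$ on $\{-M,\dots,M\}$.*

*Proof.* If such exponents exist, the subadditivity of $\sqrt{\Psi_M}$ gives $\rho_M\ge\sqrt{\Psi_M}$. Hence $D(M)\le M^{o(1)}$.

Conversely, let $n=\lceil(1+M)^{2b}\rceil$ and $\Delta=D(M)^{-1/2}$. Let $R$ run over the $O(\log M)$ powers of two between $\frac12\min f$ and $\max f$, both taken over $0<|y|\le M$. Let $g_R$ be the function from Lemma 1.

If $f(y)\ge R$, then $d_R(y)\ge\Delta$, so $g_R(y)=1$. Moreover, $1/n\le f(y)/R$ for $y\ne0$, so $g_R(y)\le8\ell^2D(M)f(y)/R$. Thus the symmetric exponent $\Psi=\sum_RRg_R$ satisfies
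$$f/2\le\Psi\le C_bD(M)(\log M)^3f\qquad(M\ge2),$$
where $C_b$ depends only on $b$. It remains to rescale $\Psi$ and apply Corollary 5. ∎

### 5.2. Examples

Suppose that $f$ is even and $\sqrt f$ is subadditive. If $f(v)\le(1-\varepsilon)f(u)$, then
$$\rho_M(u-v)\ge\sqrt{f(u)}-\sqrt{f(v)}\ge\tfrac\varepsilon2\sqrt{f(u)}.$$
Hence $\kappa_\varepsilon\le4\varepsilon^{-2}$, and one pass with $C\varepsilon^{-4}\ell^7$ bits suffices. This covers $f(y)=\operatorname{dist}(0,y)^s$ for every translation invariant metric on $\mathbb Z$ and every $s\in(0,2]$.

Next, let $\|\cdot\|$ denote the distance to the nearest integer and let $\vartheta$ be the golden ratio. Take $f(y)=\|\vartheta y\|^s$ with $s>2$, and let $M\ge n$. This function is bounded and nearly periodic.

For all $t\ge0$ we have $t^s+1/n\ge t^2n^{2/s-1}$. Applying this with $t=\|\vartheta y_j\|/\|\vartheta u\|$ gives, for the pairs in (2),
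$$d_{f(u)}(u-v)\ge n^{1/s-1/2}\,\frac{\|\vartheta(u-v)\|}{\|\vartheta u\|}\ge\frac\varepsilon s\,n^{1/s-1/2}.$$
In the other direction, take a Fibonacci number $y\asymp n^{1/s}$, so that $\|\vartheta y\|\asymp n^{-1/s}$. Put $k=\lfloor1/(2\|\vartheta y\|)\rfloor$ and $u=ky$. For large $n$ we have $|u|\le M$ and $f(u)\asymp1$, while $d_{f(u)}(u)\lesssim k/\sqrt n\asymp n^{1/s-1/2}$. Here the constants depend on $s$. For fixed $\varepsilon$ and any fixed number of passes, the space complexity is therefore $n^{1-2/s}$ up to powers of $\ell$.

### 5.3. Vector-valued frequencies

The bounds (3) extend to $A\subseteq\{-M,\dots,M\}^q$, with $\ell$ replaced by $q\ell$, provided intermediate entries of the stream may reach $M(1+\sqrt n)$. In Sections 2, 3 and 6, one integrates over $[-\pi,\pi]^q$ and reads $\theta y$ as a scalar product. In Section 7, Lemma 8 is no longer needed. A path of length greater than one gives a trivial lower bound, and any other path has at most $\sqrt n$ steps.

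### 5.4. Remaining gaps

The bounds (3) do not determine the exact powers of $\ell$ and $\varepsilon$. For one pass, they also involve two different accuracy levels. The lower bounds use deletions, so they do not settle the insertion-only model. Finally, our decoder runs in time polynomial in $nM/\varepsilon$, and we have not tried to make it faster.

## 6. Proofs

### 6.1. The spectral measure

Lemma 1 is a translation invariant, single-scale relative of Bourgain's embedding theorem [6]. Exponential weights of the type used below are familiar from estimates for random walks, such as the Varopoulos–Carne bound [11].

*Proof of Lemma 1.* Write $d=d_R$ and $\mathcal B=\{z:d(z)<\Delta/2\}$. Every step in (1) costs at least $n^{-1/2}$ and moves by at most $M$. Hence $|\mathcal B|\le M\sqrt n+1\le e^\ell/4$. Define
$$\Phi(z)=\big(e^{-\ell d(z)/\Delta}-e^{-\ell/2}\big)_+,\qquad\mu(d\theta)=\frac{\big|\sum_z\Phi(z)e^{\mathrm i\theta z}\big|^2}{2\pi\|\Phi\|_2^2}\,d\theta.$$
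The support of $\Phi$ is $\mathcal B$, and $\|\Phi\|_2\ge\Phi(0)\ge1/2$. By Parseval's identity, $\mu$ is a probability measure and
$$g(y)=1-\frac{\sum_z\Phi(z)\Phi(z+y)}{\|\Phi\|_2^2}=\frac{\|\Phi(\cdot+y)-\Phi\|_2^2}{2\|\Phi\|_2^2}.$$
Since $\Phi\ge0$, we have $0\le g\le1$. If $d(y)\ge\Delta$, then $z$ and $z+y$ cannot both lie in $\mathcal B$, so $g(y)=1$.

For the upper bound, assume $d(y)<\infty$. Given $z$, let $z'$ be whichever of $z$ and $z+y$ has the smaller value of $d$. If $z'\notin\mathcal B$, then $\Phi(z+y)=\Phi(z)=0$. Otherwise the mean value theorem gives
$$|\Phi(z+y)-\Phi(z)|\le\ell\Delta^{-1}d(y)\,e^{-\ell d(z')/\Delta}.$$
Each $z'$ arises from at most two values of $z$. Furthermore,
$$\sum_{z\in\mathcal B}e^{-2\ell d(z)/\Delta}\le2\|\Phi\|_2^2+2|\mathcal B|e^{-\ell}\le4\|\Phi\|_2^2.$$
Therefore $\|\Phi(\cdot+y)-\Phi\|_2^2\le8\ell^2\Delta^{-2}d(y)^2\|\Phi\|_2^2$, as required. ∎

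### 6.2. Auxiliary lemmas

In the notation of Section 3, let $V_\lambda=\sum_{r=0}^L2^r\sum_{i\in I_r}\chi_r(\lambda f(x_i))$.

**Lemma 7.** *Fix a guess $G\ge F$. With probability at least $3/4$, both of the following hold:*

*(a) $F(x^r)\le20(L+1)2^{-r}G$ for all $r$;*

*(b) $|V_\lambda-\lambda F|\le\delta G$ for $\lambda=1-\eta$ and for $\lambda=1/(1-\eta)$.*

*Proof.* Since $\mathbb EF(x^r)=2^{-r}F$, Markov's inequality shows that (a) fails with probability at most $1/20$.

We have $\sum_r\chi_r(t)=(t-\tau_L)_+$. Hence $|\mathbb EV_\lambda-\lambda F|\le n\tau_L\le\tau_0\le\delta G/2$. The term with $r=0$ is deterministic, and $\chi_r\le\tau_r$ for $r\ge1$. By pairwise independence,
$$\operatorname{Var}V_\lambda\le\sum_{r\ge1}2^r\sum_i\chi_r(\lambda f(x_i))^2\le\tau_0\lambda F\le\frac{\lambda\delta^2G^2}{100}.$$
As $\lambda\le6/5$, Chebyshev's inequality bounds the failure probability in (b) by $1/20$ for each value of $\lambda$. ∎

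**Lemma 8.** *Let $u,v$ and $e_1,\dots,e_k$ be integers in $[-M,M]$ with $u-v=\sum_je_j$. The steps $e_j$ can be ordered so that the resulting path from $v$ to $u$ stays in $[-M,M]$. After erasing loops, at most $2M$ steps remain.*

*Proof.* From a nonnegative position take a negative step, and from a negative position take a positive step. Such moves stay in $[-M,M]$. Once the required kind of step is unavailable, the rest of the path is monotone and ends at $u$. A path without loops visits at most $2M+1$ points. ∎

## 7. Proof of the lower bound: Theorem 4

Consider a $p$-pass algorithm with $S\ge1$ bits and accuracy $\varepsilon$. Let $u,v\in A$ satisfy $R:=f(u)>0$ and $f(v)\le(1-3\varepsilon)R$, and put $\Delta=d_R(u-v)$. We show that
$$pS\ge c\,\varepsilon\Delta^{-2}\qquad\text{if }p=1\text{ or }v=0.\tag{11}$$
The case $p=1$ gives the second bound of the theorem. The case $v=0$ gives the first, since an algorithm with accuracy $\varepsilon\le1/3$ also has accuracy $1/3$.

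Steps 2 and 3 follow the method of [4]. The additional ingredient is the weighting of a path whose steps have unequal costs. We use the Hellinger distance $H^2(P,Q)=1-\sum\sqrt{PQ}$, reading sums as integrals where necessary.

**Step 1: Constructing the inputs.** By Lemma 8, an optimal representation in (1) gives a path $v=z_0,z_1,\dots,z_k=u$ in $[-M,M]$ with $z_j-z_{j-1}=\pm y_j$ and $y_j\in A$. Label the endpoints of step $j$ as $z_j^+$ and $z_j^-$, so that $z_j^+-z_j^-=y_j$. Set
$$w_j=\frac{f(y_j)}R+\frac1n,\qquad Z=\sum_jw_j^{-1/2},\qquad\nu_j=\frac{w_j^{-1/2}}Z,\qquad m=\Big\lfloor\frac{\varepsilon Z}{10\Delta}\Big\rfloor.$$
Since $\Delta=\sum_j\sqrt{w_j}$, we have
$$\sum_j\nu_jw_j=\frac\Delta Z,\qquad\sum_j\frac1{\nu_j}=Z\Delta.\tag{12}$$
The first identity and $w_j\ge1/n$ show that $m\le n$. The second gives $Z\Delta\ge1$. If $m=0$, it follows that $\varepsilon\Delta^{-2}\le\varepsilon Z/\Delta<10$, and (11) is trivial. We may thus assume $m\ge1$, and then $m\ge\varepsilon Z/(20\Delta)$.

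For $i=1,\dots,m$, draw independently a step $j_i\sim\nu$, a uniform side $\sigma_i\in\{\mathsf A,\mathsf B\}$ and a uniform bit $\xi_i$. Writing $j=j_i$, define
$$(a_i,b_i)=\begin{cases}(z_j^-+\xi_iy_j,\ z_j^-),&\sigma_i=\mathsf A,\\ (z_j^+,\ z_j^+-\xi_iy_j),&\sigma_i=\mathsf B.\end{cases}$$
The stream first adds $a_i$ to coordinate $i$ for all $i\le m$, and then subtracts $b_i$ for all $i\le m$. It is a valid stream, with final entries $\xi_iy_{j_i}\in A$.

Alice runs the algorithm on the first half and Bob on the second. Each sends the memory state on finishing a half, so the transcript $\Pi$ has at most $2pS$ bits. Let $W$ consist of all pairs $(j_i,\sigma_i)$ together with the random bits of the algorithm. The output is a function of $(W,\Pi)$.

**Step 2: Bounding the distance along the path.** The bits $\xi_i$ are independent given $W$. Hence
$$\sum_{i=1}^mI(\xi_i;\Pi\mid W)\le I(\xi_1,\dots,\xi_m;\Pi\mid W)\le2pS.$$
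Fix an index $i$ with $I(\xi_i;\Pi\mid W)\le2pS/m$, and let $W'$ be $W$ without $(j_i,\sigma_i)$. Denote by $P_{a,b}$ the law of $(W',\Pi)$ when $(a_i,b_i)$ is set to $(a,b)$ and all other coordinates are drawn as above. On streams that violate the promise, we extend the rules of the algorithm arbitrarily.

Suppose that a uniform bit selects one of two laws $P,Q$, and let $\bar P=(P+Q)/2$. The mutual information between the bit and the sample is
$$\tfrac12\mathrm{KL}(P\|\bar P)+\tfrac12\mathrm{KL}(Q\|\bar P)\ge H^2(P,\bar P)+H^2(Q,\bar P)\ge\tfrac12H^2(P,Q).$$
Since $W'$ is independent of $(\xi_i,j_i,\sigma_i)$, conditioning on $(j_i,\sigma_i)$ yields
$$\frac{2pS}m\ge\frac14\sum_j\nu_j\Big[H^2\big(P_{z_j^-,z_j^-},P_{z_j^+,z_j^-}\big)+H^2\big(P_{z_j^+,z_j^+},P_{z_j^+,z_j^-}\big)\Big].$$
Put $H_j=H(P_{z_{j-1},z_{j-1}},P_{z_j,z_j})$. By the triangle inequality, $H_j^2$ is at most twice the expression in brackets. Thus $\sum_j\nu_jH_j^2\le16pS/m$. The Cauchy–Schwarz inequality and (12) give
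$$H^2(P_{u,u},P_{v,v})\le\Big(\sum_jH_j\Big)^2\le\frac{16pS}m\,Z\Delta\le\frac{320\,pS\Delta^2}\varepsilon.\tag{13}$$

**Step 3: Separating the endpoints.** By (12), the coordinates other than $i$ contribute at most $mR\Delta/Z\le\varepsilon R/10$ to $F$ in expectation. Their contribution therefore exceeds $\varepsilon R$ with probability at most $1/10$.

Under $P_{u,0}$ we have $F\ge R$, so the output is at least $(1-\varepsilon)R$ with probability at least $2/3$. Under $P_{v,0}$ we have $F\le(1-2\varepsilon)R$ with probability at least $9/10$. Since $(1+\varepsilon)(1-2\varepsilon)<1-\varepsilon$, the output is then at least $(1-\varepsilon)R$ with probability at most $1/3+1/10$. The total variation distance between the two laws thus exceeds $1/5$. As it is at most $\sqrt2H$, we get
$$H^2(P_{u,0},P_{v,0})\ge1/50.\tag{14}$$

Given $W'$, Alice's other entries depend only on the bits with side $\mathsf A$, and Bob's only on the bits with side $\mathsf B$. They are therefore independent.

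Suppose that $p=1$. Let $Q_a$ be the joint law of $W'$ and Alice's message. It is a marginal of $P_{a,b}$ for every $b$. Moreover, $P_{a,0}$ is obtained from $Q_a$ by a Markov kernel that does not depend on $a$. By data processing,
$$H(P_{u,u},P_{v,v})\ge H(Q_u,Q_v)\ge H(P_{u,0},P_{v,0}).$$

Suppose now that $v=0$. Given $W'$, the inputs that produce a given transcript form a product set. By the independence just noted, $P_{a,b}=\alpha_a\beta_b$ for nonnegative functions $\alpha_a,\beta_b$ of $(W',\Pi)$. Using $\sqrt{\beta_u\beta_0}\le(\beta_u+\beta_0)/2$, we find
$$\sum\sqrt{P_{u,u}P_{0,0}}\le\frac12\sum\sqrt{P_{u,u}P_{0,u}}+\frac12\sum\sqrt{P_{u,0}P_{0,0}}\le1-\frac12H^2(P_{u,0},P_{0,0}).$$

In both cases, (14) gives $H^2(P_{u,u},P_{v,v})\ge1/100$. Comparing with (13) yields $pS\ge\varepsilon\Delta^{-2}/32000$, which proves (11) and the theorem. ∎
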